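\documentclass[12pt,reqno]{amsart}
\usepackage[centering,text={432pt,624pt}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Maximizers on Wiener chaos]{Global maximizers for moment inequalities on Wiener chaos}
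\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Hermite polynomials of one variable are the only maximizers of the ratio between the $L^q$ and $L^2$ norms on the $k$-th Wiener chaos, for every degree $k$, every dimension, and every real exponent $q\geq 4$. This answers, in that range, a question of Janson, who treated even integers $q$.
The argument shows that any other critical point forces a multiple eigenvalue on an associated positive operator, and that the trace of this operator over a plane is too small to accommodate it.
We deduce the optimal constant in the Khintchine--Bonami inequality for Rademacher chaos of arbitrary order when $q\geq 4$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The $k$-th {\it Wiener chaos} $\Hc_k=\Hc_k(\R^n)$ consists of the real polynomials $f$ on $\R^n$ which satisfy $Lf=-kf$, where $L=\Delta-x\cdot\nabla$ is the Ornstein--Uhlenbeck operator.
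Let $\|\cdot\|_q$ denote the $L^q$ norm with respect to the standard Gaussian measure $\gamma_n$.
A basic consequence of Nelson's hypercontractivity theorem \cite{Ne73} is the dimension-free inequality
\begin{equation}\label{eq:chaos}
\|f\|_q\leq {\bf C}_{k,q}\|f\|_2,\qquad f\in\Hc_k(\R^n),\quad 2<q<\infty.
\end{equation}
We write ${\bf C}_{k,q}$ for the least constant which works for all $n$. Nelson's theorem gives ${\bf C}_{k,q}\leq(q-1)^{k/2}$.
The natural candidates for maximizers are the {\it Wick powers}
\[
x\mapsto h_k(\xi\cdot x),\qquad \xi\in\R^n,\quad |\xi|=1,
\]
where $h_k$ is the Hermite polynomial of degree $k$, normalized by $\|h_k\|_2=1$ and positivity of the leading coefficient.

If $q$ is an even integer, then $\|f\|_q^q$ expands into a sum of contractions of the coefficient tensor of $f$, each of which is largest for a Wick power. In this way Janson \cite[Ch.\ V]{Ja97} obtained ${\bf C}_{k,q}=\|h_k\|_q$ for $q\in2\N$, and he raised the question of other exponents.
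The problem was taken up by Larsson-Cohn \cite{LC02}, who found the asymptotics
\begin{equation}\label{eq:LC}
\|h_k\|_q\sim\Big(\frac2\pi\Big)^{\frac14}\Big(\frac{q-1}{2(q-2)}\Big)^{\frac{q-1}{2q}}k^{-\frac14}(q-1)^{\frac k2},\qquad k\to\infty,\quad q>2.
\end{equation}
For $q\geq4$, the even case and hypercontractivity together determine the order of growth of ${\bf C}_{k,q}$, but not its value.
We know of no result which identifies ${\bf C}_{k,q}$ for general $k$ at a single exponent $q>2$ outside $2\N$.
Here we do so on a half-line which is independent of the degree.

\begin{theorem}\label{thm:main}
Let $n,k\geq1$ be integers, and let $q\geq4$ be real. Then
\begin{equation}\label{eq:main}
\|f\|_q\leq\|h_k\|_q\|f\|_2,\qquad\text{for all }f\in\Hc_k(\R^n).
\end{equation}
Equality holds if and only if $f$ is a scalar multiple of a Wick power.
\end{theorem}

\noindent By density, \eqref{eq:main} extends to the $k$-th chaos of any Gaussian Hilbert space, and in particular to multiple Wiener--It\^o integrals.
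We do not settle the range $2<q<4$; see Remark \ref{rem:below4}.

Inequality \eqref{eq:chaos} has a discrete counterpart, due to Bonami \cite{Bo70}, for homogeneous multilinear polynomials in independent random signs $\eps_1,\eps_2,\ldots$.
In degree one this is Khintchine's inequality, whose optimal constants were determined by Haagerup \cite{Ha81}. For moment comparisons in higher degree we refer to \cite{IT19}.
Theorem \ref{thm:main} yields the optimal constant in every degree.

\begin{theorem}\label{thm:rademacher}
Let $n\geq k\geq1$ and $q\geq4$. For all vectors $b_S$ in a Hilbert space, indexed by the $k$-element subsets $S\subset\{1,\ldots,n\}$,
\begin{equation}\label{eq:rademacher}
\Big(\E\Big|\sum_{|S|=k}b_S\prod_{i\in S}\eps_i\Big|^q\Big)^{\frac1q}\leq\|h_k\|_q\Big(\sum_{|S|=k}|b_S|^2\Big)^{\frac12}.
\end{equation}
No smaller constant works for all $n$, even for real coefficients.
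\end{theorem}

\noindent A further consequence concerns the orthogonal projection $P_k$ onto $\Hc_k$.

\begin{corollary}\label{cor:projection}
Let $1<r\leq\frac43$ and $q=\frac r{r-1}$. The norm of $P_k:L^r(\gamma_n)\to L^2(\gamma_n)$ equals $\|h_k\|_q$, for all $n,k\geq1$.
\end{corollary}

The strategy comes from the work of Oliveira e Silva \& Quilodr\'an \cite{OSQ21} on Fourier extension from spheres, which in turn draws on Garsia, Rodemich \& Rumsey \cite{GRR69}.
In \cite[\S\S 4--6]{OSQ21}, a critical point $f$ with eigenvalue $\lambda$ gives rise to a positive operator, and the symmetries of the problem produce eigenfunctions of that operator with eigenvalue $\lambda/(q-1)$. The less symmetric $f$ is, the more of them there are. A bound for the trace then rules out all competitors, and propagates the sharp inequality from one even exponent to the next. (Real exponents on the two-dimensional sphere are the subject of the recent paper \cite{TX26}.)

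Two changes are needed on Wiener chaos.
First, the dimension is unbounded, and so the full trace is of no use. We replace it by the trace over a plane of eigenfunctions.
Second, we bootstrap from even to {\it real} exponents. This is possible because, at even exponents, the partial trace falls short of the required value by a fixed factor, which is enough to pay for interpolation.

\subsection{Outline}
In \S\ref{sec:eigen}, we construct the eigenfunctions and reduce Theorem \ref{thm:main} to either of two inequalities for pairs of orthonormal polynomials.
In \S\ref{sec:even}, we estimate the relevant quantities at even exponents.
Lower bounds for the moments of $h_k$ of real order are the subject of \S\ref{sec:hermite}.
These lead in \S\ref{sec:bootstrap} to two ways of moving between exponents, one suited to large degrees and the other to small degrees. They are combined in \S\ref{sec:proof} to prove Theorem \ref{thm:main}.
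Theorem \ref{thm:rademacher} and Corollary \ref{cor:projection} are deduced in \S\ref{sec:applications}.
All numerical values below come from evaluating elementary functions at explicit points.

\subsection{Notation}
Outside of \S\ref{sec:applications}, $\E$ denotes integration against the standard Gaussian measure in the appropriate dimension. We set
\[
M_k(q):=\E|h_k|^q,\qquad a_k:=M_k(4),\qquad \alpha:=2^{-1/2}.
\]
We will use the identities $h_k'=\sqrt k\,h_{k-1}$ and $\sqrt{k+1}\,h_{k+1}=xh_k-h_k'$.
The class $\Dc_j$ consists of all functions
\[
\rho=\tfrac12(g_1^2+g_2^2),\qquad g_1,g_2\in\Hc_j(\R^n)\text{ orthonormal in }L^2(\gamma_n).
\]
Statements about $\Hc_k$ and $\Dc_j$ are meant to hold for every $n$.
Theorem \ref{thm:main} is trivial for $k=1$, so $k\geq2$ throughout \S\S\ref{sec:eigen}--\ref{sec:proof}.

\section{Eigenfunctions generated by rotations}\label{sec:eigen}

Let $q>2$. The functional $f\mapsto\|f\|_q^q$ is continuously differentiable on the finite dimensional space $\Hc_k(\R^n)$, and attains its maximum on the $L^2$ unit sphere. Its critical points on that sphere are the unit vectors satisfying
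\begin{equation}\label{eq:EL}
P_k(|f|^{q-2}f)=\lambda f,\qquad\lambda=\|f\|_q^q.
\end{equation}
To such an $f$ we attach the positive operator
\[
T_f:\Hc_{k-1}\to\Hc_{k-1},\qquad T_fg:=P_{k-1}(|f|^{q-2}g).
\]

The relevant symmetry becomes visible after adding a variable $y$. Rotating $f$ in the plane spanned by $v\in\R^n$ and the $y$-axis produces the velocity $y\,\partial_vf$, and multiplication by $y$ embeds $\Hc_{k-1}(\R^n)$ isometrically into $\Hc_k(\R^{n+1})$. This suggests the following analogue of \cite[Prop.\ 5.2]{OSQ21}.

\begin{proposition}\label{prop:eigen}
If the unit vector $f\in\Hc_k(\R^n)$ satisfies \eqref{eq:EL}, then
\[
T_f(\partial_vf)=\frac{\lambda}{q-1}\,\partial_vf,\qquad\text{for every }v\in\R^n.
\]
\end{proposition}

\begin{proof}
The operator $\partial_v$ maps $\Hc_k$ to $\Hc_{k-1}$, and its Gaussian adjoint $\partial_v^*=v\cdot x-\partial_v$ maps $\Hc_{k-1}$ to $\Hc_k$. For $g\in\Hc_{k-1}$, two integrations by parts and \eqref{eq:EL} give
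\[
(q-1)\E[|f|^{q-2}(\partial_vf)g]=\E[|f|^{q-2}f\,\partial_v^*g]=\lambda\E[f\,\partial_v^*g]=\lambda\E[(\partial_vf)g].\qedhere
\]
\end{proof}

For a unit vector $f\in\Hc_k$ and $\rho\in\Dc_{k-1}$, define
\begin{equation}\label{eq:defS}
S_q(f,\rho):=(q-1)\,\E[|f|^{q-2}\rho].
\end{equation}
Up to the factor $\frac{q-1}2$, this is the trace of $T_f$ over the plane which defines $\rho$.

\begin{proposition}\label{prop:reduction}
Fix $k\geq2$ and $q>2$. Each of the following conditions implies the conclusion of Theorem \ref{thm:main} for the pair $(k,q)$:
\begin{enumerate}
\item[(A)] $S_q(f,\rho)<M_k(q)$, for all unit vectors $f\in\Hc_k$ and all $\rho\in\Dc_{k-1}$;
\item[(B)] $(q-1)\|\rho\|_{q/2}<M_k(q)^{2/q}$, for all $\rho\in\Dc_{k-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f$ be a unit maximizer, and suppose that neither $f$ nor $-f$ is a Wick power. Then the linear map $v\mapsto\partial_vf$ has rank at least two. Indeed, otherwise $f$ would depend on a single linear form, and $\Hc_k(\R)$ is spanned by $h_k$.
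Choose orthonormal $g_1,g_2$ in the range of this map, and let $\rho=\frac12(g_1^2+g_2^2)$. Proposition \ref{prop:eigen} and H\"older's inequality yield
\[
\|f\|_q^q=S_q(f,\rho)\leq\|f\|_q^{q-2}\,(q-1)\|\rho\|_{q/2}.
\]
Under (A) or (B) we obtain $\|f\|_q^q<M_k(q)$, which contradicts maximality.
\end{proof}

\section{Partial traces at even exponents}\label{sec:even}

For a symmetric tensor $u\in(\R^n)^{\otimes a}$, let $I_a(u)$ be the element of $\Hc_a$ with leading part $\langle u,x^{\otimes a}\rangle$. Every element of $\Hc_a$ has this form, and $\|I_a(u)\|_2^2=a!\,|u|^2$, where $|\cdot|$ is the Euclidean norm. The product formula \cite[\S1.1.2]{Nu06} reads
\begin{equation}\label{eq:product}
I_a(u)I_b(v)=\sum_{r=0}^{\min(a,b)}r!\binom ar\binom br I_{a+b-2r}\big(\Pi(u\otimes_rv)\big).
\end{equation}
Here $\otimes_r$ contracts $r$ pairs of indices, and $\Pi$ is the orthogonal projection onto symmetric tensors.
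For $n=1$, it shows that products of Hermite polynomials have nonnegative Hermite coefficients, and hence nonnegative mean. In particular,
\begin{equation}\label{eq:square}
h_j^2=\sum_{i=0}^jc_{j,i}\,h_{2i},\qquad c_{j,i}=\binom ji\binom{2i}{i}^{1/2},\qquad \Big(1-\frac ij\Big)c_{j,i}=c_{j-1,i}.
\end{equation}

Given polynomials $F$ on $\R^n$ and $\Psi$ on $\R$, write $F\preceq\Psi$ if $\|P_mF\|_2\leq\E[\Psi h_m]$ for all $m\geq0$. This implies $\E F\leq\E\Psi$, and every unit vector $f\in\Hc_k$ satisfies $f\preceq h_k$. Since $|\Pi(u\otimes_rv)|\leq|u||v|$, comparing \eqref{eq:product} with its one-dimensional case gives
\begin{equation}\label{eq:domination}
F_1\preceq\Psi_1,\quad F_2\preceq\Psi_2\quad\Longrightarrow\quad F_1F_2\preceq\Psi_1\Psi_2.
\end{equation}
This is the mechanism behind Janson's result for even exponents.
Our gain comes from the next lemma, which limits how much two orthonormal tensors can overlap after contraction. It is the two-eigenvalue case of a majorization theorem of Lieb \& Solovej \cite{LS16}. We include a short proof, which follows their idea of inducting on the degree.

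\begin{lemma}\label{lem:tensors}
Let $j\geq1$, and let $u_1,u_2\in(\R^n)^{\otimes j}$ be symmetric and orthonormal. For $0\leq i\leq j$, regard
\[
R_i:=u_1\otimes_{j-i}u_1+u_2\otimes_{j-i}u_2
\]
as a positive semidefinite operator on $(\R^n)^{\otimes i}$. Its operator norm is at most $2-i/j$.
\end{lemma}

\begin{proof}
We have $R_0=2$, and $R_j$ is an orthogonal projection. This settles the cases $i\in\{0,j\}$, and with them $j=1$. Let $0<i<j$, put $b=j-i$, and assume the lemma in degree $b$.

The range of $R_i$ consists of symmetric tensors, so it suffices to bound $\langle R_iv,v\rangle$ for symmetric unit $v$. Define $Aw=\Pi(v\otimes w)$ on symmetric tensors $w$ of order $b$. Then $\langle R_iv,v\rangle=|A^*u_1|^2+|A^*u_2|^2$ is at most the sum of the two largest eigenvalues of $AA^*$. The operators $AA^*$ and $A^*A$ have the same nonzero eigenvalues, and $n\geq2$. Hence there are orthonormal symmetric $w_1,w_2$ with
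\[
\langle R_iv,v\rangle\leq\sum_{l=1}^2|Aw_l|^2=\frac1{j!}\sum_{\pi}\sum_{l=1}^2\big\langle v\otimes w_l,\pi(v\otimes w_l)\big\rangle,
\]
where $\pi$ runs over the permutations of the $j$ indices. If $\pi$ moves exactly $r$ of the first $i$ indices to the last $b$ places, then the sum over $l$ equals
\[
\tr\big[(v\otimes_{i-r}v)(w_1\otimes_{b-r}w_1+w_2\otimes_{b-r}w_2)\big].
\]
The first factor is positive semidefinite with trace one, so by induction this is at most $2-r/b$. The average of $r$ over all $\pi$ is $ib/j$, and the bound follows.
\end{proof}

By \eqref{eq:square}, $a_k=\sum_i\binom ki^2\binom{2i}i$. This is the sum of the squares of the trinomial coefficients of order $k$, and so it equals the mean of $|1+e^{i\theta}+e^{i\phi}|^{2k}$ over the torus. Thus the sequence $a_k$ is log-convex, that is, $a_k/a_{k-1}$ is nondecreasing. Its first terms are
\begin{equation}\label{eq:ak}
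(a_0,\ldots,a_7)=(1,\ 3,\ 15,\ 93,\ 639,\ 4653,\ 35169,\ 272835).
\end{equation}
Consequently, the sequence
\begin{equation}\label{eq:rk}
r_k:=\frac{9(a_{k-1}+a_{k-2})}{2a_k}
\end{equation}
is nonincreasing, with $r_4<0.7606$ and $r_7<0.6569$.

\begin{proposition}\label{prop:even}
Let $k\geq2$, let $\rho\in\Dc_{k-1}$, and let $f\in\Hc_k$ be a unit vector. Then
\begin{equation}\label{eq:rho4}
9\,\|\rho\|_2^2\leq r_k\,M_k(4).
\end{equation}
Moreover, for every even integer $p\geq4$,
\begin{align}
\|\rho\|_{p/2}&\leq\alpha\|h_{k-1}\|_p^2+(1-\alpha)\|h_{k-2}\|_p^2,\label{eq:rhop}\\
S_p(f,\rho)&\leq\Big(\alpha+\frac{1-\alpha}{p-1}\Big)M_k(p).\label{eq:Sp}
\end{align}
\end{proposition}

\begin{proof}
Put $j=k-1$, and write the polynomials which define $\rho$ as $g_l=I_j(u_l)/\sqrt{j!}$. Only even chaoses occur in $\rho$, and \eqref{eq:product} gives $\|P_{2i}\rho\|_2=\frac12c_{j,i}|\Pi R_i|$.
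Let $s=1-i/j$. The operator $R_i$ has trace $2$, and by Lemma \ref{lem:tensors} its largest eigenvalue $\mu$ is at most $1+s$. If $\mu\leq1$, then $\tr R_i^2\leq2$. Otherwise $\tr R_i^2\leq\mu^2+(2-\mu)^2\leq2(1+s^2)$. In both cases,
\begin{equation}\label{eq:components}
\|P_{2i}\rho\|_2\leq c_{j,i}\Big(\frac{1+s^2}2\Big)^{1/2}.
\end{equation}
We square, sum over $i$, and use $sc_{j,i}=c_{j-1,i}$. The result is $\|\rho\|_2^2\leq\frac12(a_j+a_{j-1})$, which is \eqref{eq:rho4}.

By convexity, $((1+s^2)/2)^{1/2}\leq\alpha+(1-\alpha)s$ on $[0,1]$. Hence \eqref{eq:components} implies
\begin{equation}\label{eq:rhodom}
\rho\preceq\alpha h_{k-1}^2+(1-\alpha)h_{k-2}^2.
\end{equation}
Since $p/2$ is an integer, \eqref{eq:domination} and Minkowski's inequality give \eqref{eq:rhop}.

It remains to prove \eqref{eq:Sp}. Abbreviate $h=h_k$. From \eqref{eq:domination} and \eqref{eq:rhodom},
\begin{equation}\label{eq:mixed}
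\E[f^{p-2}\rho]\leq\alpha\E[h^{p-2}h_{k-1}^2]+(1-\alpha)\E[h^{p-2}h_{k-2}^2].
\end{equation}
Testing $Lh=-kh$ against $h^{p-1}$ shows that
\begin{equation}\label{eq:first}
(p-1)\E[h^{p-2}h_{k-1}^2]=M_k(p).
\end{equation}
Next, we test $Lh'=-(k-1)h'$ against $h^{p-2}h'$, and insert the Christoffel--Darboux identity $h'^2-hh''=\sum_{i<k}h_i^2$:
\begin{align*}
(k-1)\E[h^{p-2}h'^2]&=\E[h^{p-2}h''^2]+(p-2)\E[h^{p-3}h'^2h'']\\
&=(p-1)\E[h^{p-2}h''^2]+(p-2)\sum_{i<k}\E[h^{p-3}h''h_i^2].
\end{align*}
The last sum is nonnegative, because products of Hermite polynomials have nonnegative mean. As $h'^2=kh_{k-1}^2$ and $h''^2=k(k-1)h_{k-2}^2$, it follows that
\[
(p-1)\E[h^{p-2}h_{k-2}^2]\leq\E[h^{p-2}h_{k-1}^2].
\]
Together with \eqref{eq:mixed} and \eqref{eq:first}, this proves \eqref{eq:Sp}.
\end{proof}

\section{Hermite moments of real order}\label{sec:hermite}

Let $z_k>0$ be the largest zero of $h_k$, and define
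\begin{equation}\label{eq:defN}
N_k(q):=2\int_{z_k}^\infty h_k^q\dd\gamma_1\leq M_k(q).
\end{equation}
The integrand is log-concave, which makes $N_k$ easier to handle than $M_k$. We first check that little is lost.

\begin{lemma}\label{lem:inner}
Let $\delta_2=1/30$, and $\delta_k=0.008$ for $k\geq3$. If $q\geq4$, then
\[
N_k(q)\geq\big(1-\delta_k^{(q-2)/2}\big)M_k(q).
\]
\end{lemma}

\begin{proof}
Let $\tau_k$ be the maximum of $h_k^2$ on $[-z_k,z_k]$. Since $h_k^2\dd\gamma_1$ is a probability measure, $M_k(q)-N_k(q)\leq\tau_k^{(q-2)/2}$, and Jensen's inequality gives $M_k(q)\geq a_k^{(q-2)/2}$. It thus suffices to show that $\tau_k/a_k\leq\delta_k$. This holds for $k=2,3$, where $\tau_2=\frac12$ and $\tau_3=\frac23$.

In general, $\tau_k$ is attained at a zero $z$ of $h_m$, $m=k-1$. The Hermite equation yields the following sums over the other zeros $z'$ of $h_m$:
\[
\sum_{z'}\frac1{z-z'}=\frac z2,\qquad\sum_{z'}\frac1{(z-z')^2}=\frac{4(m-1)-z^2}{12}.
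\]
By Cauchy--Schwarz, we get Laguerre's bound $z^2\leq4(m-1)^2/(m+2)$; see \cite[\S6.2]{Sz75}. Indritz's inequality \cite{In61} states that $h_k(x)^2\leq e^{x^2/2}$ for all real $x$. Therefore
\[
\tau_k\leq t_k:=\exp\Big(\frac{2(k-2)^2}{k+1}\Big)=\exp\Big(2k-10+\frac{18}{k+1}\Big).
\]
By \eqref{eq:ak}, $t_4/a_4<0.0078$ and $t_5/a_5<0.0044$. For $k\geq6$, we have $t_k/t_{k-1}<e^2<a_6/a_5\leq a_k/a_{k-1}$, so the quotient keeps decreasing.
\end{proof}

\begin{proposition}\label{prop:lobe}
Let $k\geq2$ and $q\geq4$. Then
\begin{align}
\frac{{\rm d}^2}{{\rm d}q^2}\log N_k(q)&\leq\frac k{2q-1},\label{eq:second}\\
\frac{\rm d}{{\rm d}q}\Big(\frac{\log N_k(q)}q-\frac k2\log(q-1)\Big)&\geq-\frac1{q^2}\Big(\frac{1+\log2}2+\frac1{q-2}\Big),\label{eq:firstder}\\
M_{k+1}(q)^{2/q}&\geq\frac k{k+1}(q-1)N_k(q)^{2/q}.\label{eq:degree}
\end{align}
\end{proposition}

\begin{proof}
On the half-line $(z_k,\infty)$, consider the probability measure $2N_k(q)^{-1}h_k^q\dd\gamma_1=e^{-V}\dd x$, and denote its averages by $\av{\cdot}$. With sums running over the zeros of $h_k$, set
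\[
\vphi:=\frac{h_k'}{h_k}=\sum_z\frac1{x-z},\qquad w:=-\vphi'=\sum_z\frac1{(x-z)^2},
\]
so that $V'=x-q\vphi$ and $V''=1+qw$. The function $\vphi$ is positive and convex, and $w\geq\vphi^2/k$ by Cauchy--Schwarz. The function $x\vphi$ is nonincreasing, as one sees by pairing $z$ with $-z$. The Hermite equation and its derivative become
\begin{equation}\label{eq:riccati}
x\vphi=\vphi^2-w+k,\qquad w'=(x-2\vphi)w-\vphi.
\end{equation}
The density vanishes to order $q\geq4$ at $z_k$. Hence
\begin{equation}\label{eq:ibp}
\av{\psi'}=\av{\psi V'}
\end{equation}
for every rational $\psi$ whose only singularity in $[z_k,\infty)$ is at most a simple pole at $z_k$. Taking $\psi=\vphi$, $\psi=x$ and $\psi=w/\vphi$ in turn, and using \eqref{eq:riccati}, we find
\begin{gather}
\av{\vphi^2}=\frac k{q-1},\qquad\av{x\vphi}=\frac{qk}{q-1}-\av w,\qquad\av{x^2}=1+q\av{x\vphi},\label{eq:moments}\\
(q-2)\av w+\av{w^2/\vphi^2}=1,\qquad\text{and so}\qquad\av w\leq\frac1{q-2}.\label{eq:W}
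\end{gather}

\noindent{\bf Proof of \eqref{eq:second}.}
The left-hand side is the variance of $\log h_k$. The Brascamp--Lieb inequality \cite[Theorem 4.1]{BL76} states that $\Var(\psi)\leq\av{\psi'^2/V''}$ when $V''>0$; it holds on any interval. Together with Jensen's inequality and \eqref{eq:moments}, it gives
\[
\Var(\log h_k)\leq\Big\langle\frac{\vphi^2}{1+q\vphi^2/k}\Big\rangle\leq\frac{\av{\vphi^2}}{1+q\av{\vphi^2}/k}=\frac k{2q-1}.
\]

\noindent{\bf Proof of \eqref{eq:firstder}.}
Let $y=x-\av x$ and $\sigma^2=\av{y^2}$. We claim that $\sigma^2\leq\frac12$.

By \eqref{eq:ibp}, $\av{V'}=0$, $\av{yV'}=1$ and $\av{y^2V'}=0$. Thus the strictly convex function $U=y/\sigma^2-V'$ is orthogonal to $1$ and to $y$. It must then change sign at least twice, so it is negative on a bounded interval $(x_1,x_2)$ and positive outside its closure. Therefore
\[
\av{y^3}/\sigma^2=\av{y^2U}=\av{(x-x_1)(x-x_2)U}\geq0.
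\]
Now take $\psi=xy$ in \eqref{eq:ibp}. As $x\vphi$ is nonincreasing, $\av{yx\vphi}\leq0$, and we obtain
\[
\av x=\av{yx^2}-q\av{yx\vphi}\geq\av{yx^2}=\av{y^3}+2\av x\sigma^2\geq2\av x\sigma^2.
\]
Since $\av x>0$, the claim follows.

Gaussians maximize entropy for a given variance, so the entropy $\av V$ is at most $\frac12\log(\pi e)$. From the definition of $V$, and from \eqref{eq:moments} and \eqref{eq:W},
\begin{align*}
q^2\frac{\rm d}{{\rm d}q}\frac{\log N_k(q)}q&=q\av{\log h_k}-\log N_k(q)=\frac{\av{x^2}}2+\frac{\log(2\pi)}2-\log2-\av V\\
&\geq\frac{q^2k}{2(q-1)}-\frac q{2(q-2)}-\frac{\log2}2.
\end{align*}
This is \eqref{eq:firstder}.

\smallskip
\noindent{\bf Proof of \eqref{eq:degree}.}
We have $\sqrt{k+1}\,h_{k+1}=(x-\vphi)h_k$ on $(z_k,\infty)$, and $|h_{k+1}|$ is even. By Jensen's inequality,
\[
(k+1)M_{k+1}(q)^{2/q}\geq N_k(q)^{2/q}\av{(x-\vphi)^2}.
\]
Finally, \eqref{eq:moments} and \eqref{eq:W} give $\av{(x-\vphi)^2}=(q-1)k+1-(q-2)\av w\geq(q-1)k$.
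\end{proof}

\section{Bootstrapping from even exponents}\label{sec:bootstrap}

Our first tool is aimed at condition (B), and its loss does not depend on $k$. For $\rho\in\Dc_{k-1}$, set
\begin{equation}\label{eq:defQ}
Q_q(\rho):=\frac{(q-1)\|\rho\|_{q/2}}{N_k(q)^{2/q}}.
\end{equation}
In view of \eqref{eq:defN}, condition (B) holds as soon as $Q_q(\rho)<1$ for all $\rho$. Define also
\begin{align*}
D(p,q)&:=\int_p^q\Big(\frac{1+\log2}2+\frac1{r-2}\Big)\frac{{\rm d}r}{r^2}\\
&\phantom{:}=\frac{\log2}2\Big(\frac1p-\frac1q\Big)+\frac14\log\frac{p(q-2)}{q(p-2)}.
\end{align*}
The values which we need are
\begin{equation}\label{eq:Dvalues}
D(4,5)<0.06292,\qquad D(4,6)<0.1009,\qquad D(6,8)<0.0439.
\end{equation}

\begin{lemma}\label{lem:nelson}
If $4\leq p\leq q$ and $\rho\in\Dc_{k-1}$, then $Q_q(\rho)\leq e^{2D(p,q)}Q_p(\rho)$.
\end{lemma}

\begin{proof}
Let $e^{2t}=\frac{q-1}{p-1}$. Nelson's theorem \cite{Ne73} states that $\|e^{tL}F\|_q\leq\|F\|_p$. The function $F=\rho^{1/2}$ is the length of the vector $G=\alpha(g_1,g_2)$, and $e^{tL}$ is an average, so
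\[
e^{tL}F\geq|e^{tL}G|=e^{-(k-1)t}F.
\]
It follows that $(q-1)\|\rho\|_{q/2}\leq\big(\frac{q-1}{p-1}\big)^k(p-1)\|\rho\|_{p/2}$. On the other hand, integrating \eqref{eq:firstder} yields
\[
N_k(q)^{2/q}\geq\Big(\frac{q-1}{p-1}\Big)^ke^{-2D(p,q)}N_k(p)^{2/p}.
\]
We conclude by dividing the two estimates.
\end{proof}

Our second tool is aimed at condition (A). Its loss grows with $k$, but it vanishes at both ends of the interval. Let
\begin{equation}\label{eq:defA}
W_k(q):=\frac k{2q-1}+\frac1{(q-1)^2},\qquad A_k(a,b):=\frac{(b-a)^2}6\big(2W_k(a)+W_k(b)\big).
\end{equation}

\begin{lemma}\label{lem:chord}
Let $4\leq a<b$, let $f\in\Hc_k$ be a unit vector, and let $\rho\in\Dc_{k-1}$. Suppose that $s_a,s_b>0$ satisfy
\[
S_a(f,\rho)\leq e^{-s_a}N_k(a),\qquad S_b(f,\rho)\leq e^{-s_b}N_k(b),\qquad A_k(a,b)<(\sqrt{s_a}+\sqrt{s_b})^2.
\]
Then $S_q(f,\rho)<N_k(q)$ for every $q\in[a,b]$.
\end{lemma}

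\begin{proof}
We may assume that $q=(1-t)a+tb$ with $0<t<1$. Put $v(r)=\log\frac{N_k(r)}{r-1}$. By H\"older's inequality, $r\mapsto\log\E[|f|^{r-2}\rho]$ is convex, whence
\begin{equation}\label{eq:chord}
\log\frac{S_q(f,\rho)}{N_k(q)}\leq-(1-t)s_a-ts_b+\big[(1-t)v(a)+tv(b)-v(q)\big].
\end{equation}
The bracket equals $\int_a^bK(r)v''(r)\dd r$, where $K\geq0$ is the tent function which vanishes at $a$ and $b$, peaks at $q$, and has integral $\frac12(b-a)^2t(1-t)$. Its barycenter is $\frac13(a+b+q)\geq\frac13(2a+b)$.

By \eqref{eq:second}, $v''\leq W_k$. The function $W_k$ is convex and decreasing, so on $[a,b]$ it lies below its chord, which is decreasing. Hence the bracket is at most $t(1-t)A_k(a,b)$. By Cauchy--Schwarz,
\[
(1-t)s_a+ts_b\geq t(1-t)(\sqrt{s_a}+\sqrt{s_b})^2,
\]
and so the right-hand side of \eqref{eq:chord} is negative.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

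By Proposition \ref{prop:reduction}, it is enough to verify (A) or (B) for each $k\geq2$ and $q\geq4$. We divide these pairs as follows:
\begin{itemize}
\item If $k\geq7$, then (B) holds for all $q\geq4$, by Lemma \ref{lem:nelson}.
\item If $4\leq k\leq6$, then the same lemma gives (B) for $4\leq q\leq5$.
\item In all remaining cases (A) holds, by Lemma \ref{lem:chord}.
\end{itemize}
Below, $f\in\Hc_k$ is an arbitrary unit vector, and $\rho\in\Dc_{k-1}$ is arbitrary.
For $k\geq3$, estimate \eqref{eq:rho4} and Lemma \ref{lem:inner} give $Q_4(\rho)^2\leq r_k/0.992$. Lemma \ref{lem:nelson} then implies
\begin{equation}\label{eq:from4}
Q_q(\rho)^2\leq\frac{r_k}{0.992}\,e^{4D(4,q)},\qquad k\geq3,\quad q\geq4.
\end{equation}

\subsection{Large degrees}
Let $k\geq7$. If $4\leq q\leq6$, then $r_k\leq r_7$ and \eqref{eq:from4} give
\[
Q_q(\rho)^2\leq\frac{0.6569}{0.992}\,e^{0.4036}<0.992.
\]

Now let $p\leq q\leq p+2$, where $p\geq6$ is even. Put $\kappa=1.0001$. By Lemma \ref{lem:inner}, $M_m(p)^{2/p}\leq\kappa N_m(p)^{2/p}$ for all $m\geq3$. Together with \eqref{eq:degree}, this shows that
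\[
\|h_{m-1}\|_p^2\leq\frac{\kappa\,m}{(m-1)(p-1)}\|h_m\|_p^2,\qquad m\geq4.
\]
We insert the cases $m=k-1\geq6$ and $m=k\geq7$ into \eqref{eq:rhop}, and obtain
\[
Q_p(\rho)\leq\kappa^3\cdot\frac76\Big(\alpha+\frac6{25}(1-\alpha)\Big)<0.908.
\]
The integrand which defines $D$ is decreasing, so $D(p,q)\leq D(6,8)$. By Lemma \ref{lem:nelson},
\[
Q_q(\rho)<0.908\,e^{0.0878}<0.992.
\]
Thus (B) holds for all $q\geq4$.

\subsection{Small degrees}
First let $4\leq k\leq6$ and $4\leq q\leq5$. Since $r_k\leq r_4$, estimate \eqref{eq:from4} gives
\begin{equation}\label{eq:upto5}
Q_q(\rho)^2\leq\frac{0.7606}{0.992}\,e^{0.25168}<0.9931^2,
\end{equation}
and (B) holds. In particular, the theorem is now proved for these degrees at $q=5$, so that $\|f\|_5^5\leq M_k(5)$. By H\"older's inequality, \eqref{eq:upto5} and Lemma \ref{lem:inner},
\[
S_5(f,\rho)\leq M_k(5)^{\frac35}\,Q_5(\rho)\,N_k(5)^{\frac25}\leq\frac{0.9931}{(1-0.008^{3/2})^{3/5}}N_k(5)\leq e^{-0.006}N_k(5).
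\]
We may therefore take $s_5=0.006$ in Lemma \ref{lem:chord} when $4\leq k\leq6$.

For even $p\geq4$ and any $k\geq2$, estimate \eqref{eq:Sp} and Lemma \ref{lem:inner} show that $S_p(f,\rho)\leq e^{-s_p}N_k(p)$ whenever
\[
s_p\leq-\log\Big(\alpha+\frac{1-\alpha}{p-1}\Big)+\log\big(1-\delta_k^{(p-2)/2}\big).
\]
The right-hand side increases with $p$, and the first term exceeds $0.2172$, $0.2669$, $0.28908$ for $p=4,6,8$, respectively. This allows the choices
\[
s_4=\begin{cases}0.183,&k=2,\\0.209,&k\geq3,\end{cases}\qquad s_6=0.265,\qquad s_p=0.289\quad(p\geq8).
\]
The quantity $A_k(a,b)$ increases with $k$, and $A_k(p,p+2)$ decreases with $p$. Table \ref{table} therefore verifies the hypothesis of Lemma \ref{lem:chord} on each remaining interval, and (A) follows there. Together with \eqref{eq:upto5}, these intervals cover all $q\geq4$ for $2\leq k\leq6$. Theorem \ref{thm:main} is proved.\qed

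\begin{table}[ht]
\centering
\begin{tabular}{|c|c||c|c|c|c|}
\hline
$k$&$[a,b]$&$s_a$&$s_b$&$A_k(a,b)$&$(\sqrt{s_a}+\sqrt{s_b})^2$\\
\hline\hline
$2$&$[4,6]$&$0.183$&$0.265$&$<0.677$&$>0.888$\\
\hline
$3$&$[4,6]$&$0.209$&$0.265$&$<0.929$&$>0.944$\\
\hline
$4,5,6$&$[5,6]$&$0.006$&$0.265$&$<0.341$&$>0.350$\\
\hline
$2,\ldots,6$&$[p,p+2]$, $p\geq6$ even&$0.265$&$0.289$&$<1.061$&$>1.107$\\
\hline
\end{tabular}
\medskip
\caption{The applications of Lemma \ref{lem:chord}.}\label{table}
\end{table}

\section{Applications}\label{sec:applications}

The passage from Gaussian variables to signs rests on a classical comparison, which goes back to Eaton \cite{Ea70}.

\begin{proof}[Proof of Theorem \ref{thm:rademacher}]
Suppose first that the coefficients are real. For $a,b\in\R$, let $u(x)=|a+bx|^q+|a-bx|^q$. Since $q\geq3$, the function $u''$ is even and convex, and hence nondecreasing on $[0,\infty)$. Then $u'$ is convex there and $u'(0)=0$, so $u'(x)/x$ is nondecreasing. In other words, $t\mapsto u(\sqrt t)$ is convex. If $X$ is a standard Gaussian variable, then Jensen's inequality gives
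\[
\E|a+b\eps_1|^q=\tfrac12u(1)\leq\tfrac12\E u(|X|)=\E|a+bX|^q.
\]
Our polynomial is affine in each variable. We may thus replace the signs by independent Gaussians, one at a time, without decreasing the $q$-th moment. The resulting polynomial $\sum_Sb_S\prod_{i\in S}x_i$ belongs to $\Hc_k(\R^n)$, and its squared $L^2$ norm is $\sum_Sb_S^2$. So \eqref{eq:rademacher} follows from Theorem \ref{thm:main}.

For coefficients in a Hilbert space, let $F_l$ be the real coordinates of the sum in an orthonormal basis. Minkowski's inequality gives $\|\sum_lF_l^2\|_{q/2}\leq\sum_l\|F_l\|_q^2$, and the real case applies to each term.

To prove optimality, let $Y_m=\binom nm^{-1/2}\sum_{|S|=m}\prod_{i\in S}\eps_i$, so that $\E Y_m^2=1$. Using $\eps_i^2=1$, one finds
\[
Y_1Y_m=\Big(\frac{(m+1)(n-m)}n\Big)^{\frac12}Y_{m+1}+\Big(\frac{m(n-m+1)}n\Big)^{\frac12}Y_{m-1}.
\]
As $n\to\infty$, this becomes the recurrence of the Hermite polynomials. Hence $Y_k$ is a polynomial of degree $k$ in $Y_1$, whose coefficients converge to those of $h_k$. By the central limit theorem, $Y_k$ converges in distribution to $h_k(X)$, and Fatou's lemma yields $\liminf_n\E|Y_k|^q\geq M_k(q)$.
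\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:projection}]
Here $q\geq4$. By H\"older's inequality and Theorem \ref{thm:main},
\[
\|P_kF\|_2^2=\E[F\,P_kF]\leq\|F\|_r\|h_k\|_q\|P_kF\|_2.
\]
For $F=(|h_k|^{q-2}h_k)(x_1)$, we have $\|P_kF\|_2\geq\E[Fh_k(x_1)]=\|F\|_r\|h_k\|_q$.
\end{proof}

\begin{remark}\label{rem:below4}
Proposition \ref{prop:reduction} is valid for all $q>2$. The restriction $q\geq4$ enters because our estimates start from an even exponent $p\leq q$ at which the partial trace has a deficit. There is none at $p=2$, where $T_f$ is the identity. We expect Wick powers to remain the only maximizers for $2<q<4$, but this is left open.
\end{remark}

\end{document}
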